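# Deterministic Truthful Combinatorial Auctions: A Polynomial Gap from Algorithms, and the Power of One Coin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a polynomial gap between algorithms and deterministic truthful mechanisms for combinatorial auctions with polynomial communication. Previously only constant-factor gaps were known. With $m$ items, submodular bidders, and one single-minded bidder who wants all the items, a greedy algorithm achieves approximation ratio 2. We show that every deterministic truthful mechanism with polynomial communication has ratio $\Omega(m^{1/16})$.

We also give a deterministic truthful mechanism for subadditive bidders whose ratio is polylogarithmic whenever no single bidder is dominant. Consequently, in the setting of our lower bound, one fair coin flip improves the best truthful ratio from polynomial to polylogarithmic.

## 1. Introduction

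In a combinatorial auction, a set $M$ of $m$ items is divided among $n$ bidders so as to maximize welfare. A basic question of algorithmic mechanism design is whether truthfulness makes this problem much harder to approximate.

For submodular bidders accessed through value queries, the answer is yes. Dobzinski [Dob11] proved this for deterministic and universally truthful mechanisms, and Dughmi and Vondrák [DV11] proved it for truthfulness in expectation. These results depend on the weakness of value queries. With demand queries, randomized truthful mechanisms achieve ratio $O(\log\log m)$ for XOS bidders [RS26] and $O((\log\log m)^3)$ for subadditive bidders [AKS21].

We study deterministic mechanisms that may use any polynomial amount of communication.

### Previous results

The best known deterministic truthful ratio for submodular, XOS or subadditive bidders is $O(\sqrt{m/\log m})$, due to Qiu and Weinberg [QW24]. It improves the $O(\sqrt m)$ bound of [DNS05].

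The known separations between truthful mechanisms and algorithms are small constants. They use Dobzinski's taxation framework [Dob16].

- For two XOS bidders, Assadi, Khandeparkar, Saxena and Weinberg [AKSW20] prove a lower bound of about $1.341$, while algorithms achieve $4/3$.
- For three bidders who are subadditive or single-minded, Ron, Thomas, Weinberg and Zhang [RTWZ24] prove a lower bound of about $2.73$, while algorithms achieve 2. They ask for a super-constant lower bound with more bidders. For any number of such bidders, algorithms achieve ratio 3 [QWZ26].

Polynomial gaps in the communication model were known for maximal-in-range mechanisms [DN07, QW24], for the stronger requirement of dominant strategies in the interactive protocol [DRV22, Qiu26], and for public projects [PSS08]. None was known for general truthful auctions; see the discussion in [Qiu26].

### New results

A *whole-lot bidder* has some value $z$ for $M$ and value 0 for every other bundle.

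**Theorem 1.** There is a constant $m_0$ with the following property. For all $n\ge100$ and $m\ge\max(n^8,m_0)$, consider auctions with $n$ submodular bidders and one whole-lot bidder. Every deterministic truthful mechanism with approximation ratio at most $\sqrt n/10$ communicates at least
$$\exp\big(m/(2n^6)\big)$$
bits. This holds even if all values are integers of size at most $4^m$ and $z$ is a suitable publicly known number.

Taking $n=\lfloor m^{1/8}\rfloor$ gives a lower bound of $\Omega(m^{1/16})$ on the ratio achievable with polynomial communication. This answers the question of [RTWZ24].

**Theorem 2.** Let $L=\lceil\log_2(8nm)\rceil$. There are a constant $C$ and a deterministic mechanism for subadditive bidders with these properties:

- On all profiles it is truthful and individually rational, and it makes $O(nL^2)$ demand and value queries.
- Its welfare is at least $\mathrm{OPT}/(CL^{10})$ whenever $\max_i v_i(M)\le \mathrm{OPT}/(CL^{12})$.

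**Corollary 3.** For subadditive bidders, with or without an additional whole-lot bidder, there is a universally truthful $O(L^{12})$-approximation with polynomial communication that uses one random bit.

For $\lfloor m^{1/8}\rfloor$ submodular bidders and one whole-lot bidder, we therefore have the following picture.

| Protocol with polynomial communication | Ratio |
|---|---|
| Deterministic algorithm | at most 2 |
| Truthful, one coin flip | $O(\log^{12}m)$ |
| Truthful, deterministic | $\Omega(m^{1/16})$ |

The first row follows by running the greedy algorithm of [LLN06] and comparing its welfare with $z$.

**Limitations.** We do not determine the worst-case deterministic ratio when all bidders are submodular. Theorem 1 needs the whole-lot bidder, and Theorem 2 needs its hypothesis on $\max_i v_i(M)$. The constant $C$ is very large. The mechanism also uses a fixed table of size $2^{O(L^2)}$, which depends only on $n$ and $m$ and is obtained by the probabilistic method. Theorem 2 is thus a result about queries and communication, not running time.

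## 2. Model

Valuations are monotone and satisfy $v(\emptyset)=0$. A demand query gives item prices, possibly infinite, and returns a bundle maximizing value minus price. Ties are broken by a fixed rule.

A deterministic mechanism is a blackboard protocol whose transcript determines the bundles $X_i$ and payments $p_i$. A protocol with $c$ bits has at most $2^c$ transcripts. The profiles that produce a given transcript form a product set.

The mechanism is *truthful* if, for all $i$, $v$ and $u$,
$$v_i(X_i(v))-p_i(v)\ \ge\ v_i(X_i(u,v_{-i}))-p_i(u,v_{-i}).$$
This is the standard ex-post notion used in [Dob16, AKSW20, RTWZ24]. A universally truthful mechanism is a distribution over deterministic truthful mechanisms.

## 3. Proof of Theorem 1

Fix a truthful mechanism with $c$ bits of communication and ratio at most $\alpha=\sqrt n/10$. The submodular bidders are $1,\dots,n$, and their domain is the set of submodular valuations with integer values at most $4^m$.

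We draw random valuations and scale them down as far as possible while the mechanism still serves one of these bidders. At that point, every winner's menus reveal the total cost of the scaling. This cost is sensitive to each other winner's exact value for his own bundle. Since menus carry little information, each winner's bundle must come from a short list. We then show that short lists force low welfare.

### 3.1 There are few menus

Fix $i$ and $v_{-i}$. Write $X(u)$ and $p(u)$ for bidder $i$'s bundle and payment on report $u$. Truthfulness for the zero valuation gives $p(u)\ge p(0)$. Define the *menu*
$$P(S)=\min\{p(u)-p(0):X(u)\supseteq S\},$$
with $\min\emptyset=\infty$. It is monotone, and $P(\emptyset)=0$. Truthfulness gives
$$u(X(u))-\big(p(u)-p(0)\big)\ge u(S)-P(S)\quad\text{for all }S.$$
Hence $p(u)-p(0)=P(X(u))$, and $X(u)$ maximizes $u(S)-P(S)$. In particular,
$$u(S)>P(S)\text{ for some }S\quad\Longrightarrow\quad X(u)\ne\emptyset. \tag{1}$$

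The next lemma is a version of Dobzinski's taxation bound [Dob16].

**Lemma 4.** Let $B\le2^m$ be a positive integer. As $v_{-i}$ varies, the rounded menu $\hat P=\min(\lfloor P\rfloor,B)$ takes at most $4^{cB}$ values.

*Proof.* The rounded menu is determined by the downward-closed families $\mathcal D=\{S:P(S)<\tau\}$ for $\tau=1,\dots,B$. Fix $\tau$. We show that at most $4^c$ such families occur.

Define $u_{\mathcal D}(S)=2^mB-d(S)$, where $d(S)=2^{m-|S|}B$ for $S\in\mathcal D$ and $d(S)=0$ otherwise. Every marginal value at $S$ lies in $[d(S)/2,d(S)]$, and $d(S')\le d(S)/2$ whenever $S'\supsetneq S$. So $u_{\mathcal D}$ is submodular and belongs to the domain.

Label each $v_{-i}$ by the two transcripts on $(u_{\mathcal D},v_{-i})$ and $(0,v_{-i})$, where $\mathcal D$ is its own family. Suppose $v_{-i}$ and $v'_{-i}$ have the same label but different families. By symmetry assume $\mathcal D'\not\subseteq\mathcal D$.

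By the product property, $u_{\mathcal D}$ receives the same bundle $X$ against both profiles, and $P(X)=P'(X)$. Under $P'$, a set in $\mathcal D'\setminus\mathcal D$ gives utility greater than $2^mB-\tau$. Hence
$$u_{\mathcal D}(X)-P(X)>2^mB-\tau.$$
This implies $P(X)<\tau$, so $X\in\mathcal D$. But then $u_{\mathcal D}(X)\le2^mB-B$, a contradiction. ∎

### 3.2 The random instance

Set
$$\varepsilon=\frac1{8n^2},\qquad \delta=\frac{\varepsilon}{12},\qquad K=\frac m\delta,\qquad H=2Km^2,$$
$$W=H(m+1),\qquad Y=5n^3W(W+1),\qquad B=2YW+1.$$
The numbers $K,H,W,Y,B$ are integers of size $m^{O(1)}$. Fix an integer $z$ with
$$\frac{YHm}{4\alpha}\le z<\frac{YHm}{2\alpha}.$$

Each bidder independently draws a type $\omega_i=(A_i,\xi_i)$. The set $A_i$ contains each item independently with probability $1/n$; similar random desired sets are used in [Dob11, DV11]. For each nonempty $S$, the noise $\xi_i(S)$ is an independent geometric variable with
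$$\Pr[\xi_i(S)\ge x]=(1-\delta)^x\qquad(x=0,1,2,\dots).$$
Put $\xi_i(\emptyset)=0$, and define
$$b_i(S)=H|S\cap A_i|+K|S|(2m-|S|),\qquad w_i=b_i+\xi_i.$$

Call $\omega_i$ *regular* if all its noise values are at most $K$. The second term of $b_i$ has first differences at least $K$ and second differences $-2K$. So for a regular type, $w_i$ is monotone and submodular. Moreover, for nonempty $S$,
$$\max(1,H|S\cap A_i|)\le w_i(S)\le H(|S\cap A_i|+1)\le W. \tag{2}$$

Call $\omega$ *valid* if all types are regular and $|\bigcup_iA_i|\ge m/2$. Regularity fails with probability at most $n2^me^{-m}$. Each item independently lies in the union with probability at least $1-1/e$. Thus $\omega$ is valid with probability at least $3/4$ when $m$ is large.

### 3.3 The cheapest active scaling

Fix a valid $\omega$. Call $y\in\{0,\dots,B\}^n$ *active* if, on the profile $(y_1w_1,\dots,y_nw_n)$, some submodular bidder receives a nonempty bundle.

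The vector $(Y,\dots,Y)$ is active. Otherwise the welfare would be at most $z$, while the optimum is at least $YHm/2>\alpha z$.

For real $x\ge0$, let $\phi(x)=x+n\max(x-Y,0)$. Its slopes are $1$ and $n+1$. Choose an active $y^*$ minimizing $\sum_i\phi(y_i)$, breaking ties by a fixed rule, and let $Z$ be the minimum. Then $Z\le nY$, so $y_i^*\le2Y$ for every $i$.

Call $i$ a *winner* if he receives a nonempty bundle at $y^*$ and $y^*_i>Y/n^2$. Let $S_i=S_i(\omega)$ be that bundle for a winner, and put $S_i=\emptyset$ for everyone else.

At $y^*$ the whole-lot bidder obtains no value. So the submodular bidders obtain welfare at least $z/\alpha\ge25YHm/n$. Non-winners contribute at most $YW/n\le2YHm/n$ in total. By (2), a winner contributes at most $2YH(|S_i\cap A_i|+1)$. Therefore every valid $\omega$ satisfies
$$\sum_i|S_i\cap A_i|\ \ge\ \frac{23m}{2n}-n\ \ge\ \frac{9m}n. \tag{3}$$

Let $P_i^{y_{-i}}$ be the menu of bidder $i$ against $(y_kw_k)_{k\ne i}$. For nonempty $S$ and $x\ge1$, define
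$$g_i(S,x)=\min\Big\{\sum_{k\ne i}\phi(y_k)+\phi\big(\hat P_i^{y_{-i}}(S)/x\big)\ :\ y_{-i}\in\{0,\dots,B\}^{n-1},\ \frac Y{n^2}\le\hat P_i^{y_{-i}}(S)<B\Big\}.$$
This function is non-increasing in $x$ and depends only on $\omega_{-i}$. It estimates the cost of the cheapest scaling at which $i$ can afford $S$, if his unscaled value for $S$ is $x$.

**Lemma 5.** For valid $\omega$:

1. $g_i(S,w_i(S))\ge Z-(n+1)$ for every $i$ and every nonempty $S$.
2. $g_i(S_i,w_i(S_i))\le Z$ for every winner $i$.
3. If $1\le x\le W$ and $g_i(S,x)<\infty$, then $g_i(S,x+1)<g_i(S,x)-2(n+1)$.

*Proof.* For part 1, take any $y_{-i}$ allowed in the minimum, and let $P$ be the corresponding menu. Put $y_i=\lfloor\hat P(S)/w_i(S)\rfloor+1\le B$. By integrality, $y_iw_i(S)\ge\hat P(S)+1>P(S)$. So $y$ is active by (1). Its cost exceeds the corresponding term of the minimum by at most $n+1$.

For part 2, let $P$ be the menu at $y^*_{-i}$. Since $i$ chooses $S_i$,
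$$P(S_i)\le y_i^*w_i(S_i)<B.$$
Lowering $y_i^*$ by one makes the vector inactive. So (1) gives
$$P(S_i)\ge(y_i^*-1)w_i(S_i)\ge Y/n^2.$$
As $Y/n^2$ is an integer, $y^*_{-i}$ is allowed in the minimum. Its term is at most $Z$.

For part 3, replacing $x$ by $x+1$ decreases each term by at least $(Y/n^2)/(W(W+1))=5n$. ∎

Let $Z_k=\min_{S\ne\emptyset}g_k(S,w_k(S))$. For a winner $k$, Lemma 5 gives $Z-(n+1)\le Z_k\le Z$. Hence, whenever both $i$ and $k$ are winners,
$$\begin{aligned}
g_i(S,w_i(S))&\ge Z_k-(n+1)\quad\text{for all }S\ne\emptyset,\\
g_i(S_i,w_i(S_i)+1)&<Z_k-(n+1).
\end{aligned} \tag{4}$$

Define the *sketch* of bidder $k$ to be the tuple of rounded menus $\hat P_k^{y_{-k}}$ over all $y_{-k}$. The number $Z_k$ is determined by this sketch and $\omega_k$. By Lemma 4, there are at most $2^\kappa$ possible sketches, where
$$\kappa=2c(B+1)^n.$$

### 3.4 Winners' bundles come from short lists

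Put $T=\kappa+8n$ and $\Lambda=T+1$.

**Lemma 6.** For each $i\ne k$ there are lists $\mathcal L_{ik}(\omega_{-k})$, each containing $\emptyset$ and having at most $\Lambda$ bundles, such that
$$\Pr\big[\omega\text{ is valid},\ i,k\text{ are winners},\ S_i\notin\mathcal L_{ik}(\omega_{-k})\big]\le2\varepsilon.$$

*Proof.* Fix $A_i$ and the types of all bidders other than $i$ and $k$. We may assume these types are regular, since otherwise the event cannot occur. Let $F(\xi_i,\omega_k)=S_i$ if the profile is valid and both $i$ and $k$ are winners. Otherwise leave $F$ undefined.

Call $\xi_i$ *wild* if, for every list of at most $T$ bundles, $F(\xi_i,\omega_k)$ is defined and outside the list with probability greater than $\varepsilon$ over $\omega_k$. A non-wild $\xi_i$ has a list with failure probability at most $\varepsilon$, to which we add $\emptyset$. So it suffices to show that $\Pr[\xi_i\text{ is wild}]\le\varepsilon$.

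Draw $N=2T/\varepsilon$ independent types $\omega_k^1,\dots,\omega_k^N$, independently of $\xi_i$. Let $\mathcal A$ be the event that $F(\xi_i,\omega_k^l)$ takes at least $T$ distinct values as $l$ varies. For wild $\xi_i$, the expected number of samples needed to see $T$ distinct values is at most $T/\varepsilon$. By Markov's inequality,
$$\Pr[\mathcal A]\ge\tfrac12\Pr[\xi_i\text{ is wild}]. \tag{5}$$

Now fix the samples and let $\xi_i$ be random. Fix a possible sketch $\sigma$ of bidder $k$, and a set $J$ of $T$ indices of regular samples. For $l\in J$, let $\zeta_l$ be the value of $Z_k$ computed from $\sigma$ and $\omega_k^l$. Let $g_i^l$ be the function $g_i$ when bidder $k$ has type $\omega_k^l$.

For nonempty $S$, let $t(S)$ be the supremum of the integers $x\ge0$ satisfying
$$g_i^l(S,b_i(S)+x)\ge\zeta_l-(n+1)\quad\text{for all }l\in J.$$
Put $t(S)=-1$ if there are none. These thresholds do not depend on $\xi_i$.

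Suppose the true sketch is $\sigma$ and the samples in $J$ give $T$ distinct values of $F$. By (4), we then have $\xi_i(S)\le t(S)$ for every nonempty $S$, with equality for at least $T$ bundles. So the product
$$\prod_{S\ne\emptyset}\Big(\mathbf 1[\xi_i(S)<t(S)]+\delta^{-1}\mathbf 1[\xi_i(S)=t(S)]\Big)$$
is at least $\delta^{-T}$. Its factors are independent. Each has expectation at most 1, because $\Pr[\xi=x]=\delta\Pr[\xi\ge x]$ for integers $x\ge0$. Hence the supposed event has probability at most $\delta^T$.

The true sketch of $k$ does not depend on $\omega_k$, so it is the same for all samples. A union bound over $\sigma$ and $J$ gives
$$\Pr[\mathcal A]\le2^\kappa\binom NT\delta^T\le2^\kappa\Big(\frac{2e\delta}{\varepsilon}\Big)^T\le2^{\kappa-T}\le\frac\varepsilon2.$$
Together with (5), this proves the lemma. ∎

Let $\mathcal E$ be the event that $\omega$ is valid and, for all $i\ne k$,
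$$S_k\ne\emptyset\quad\Longrightarrow\quad S_i\in\mathcal L_{ik}(\omega_{-k}). \tag{6}$$
Then $\Pr[\mathcal E]\ge3/4-2\varepsilon n^2=1/2$.

### 3.5 Short lists force low welfare

**Lemma 7.** Some $\omega\in\mathcal E$ satisfies
$$\sum_i|S_i\cap A_i|\le 6m/n+3n^5\ln\Lambda.$$

*Proof.* We cover most of each $S_i$ by a set that depends only weakly on $A_i$, while keeping these sets disjoint. For convenience, put $S_i(\omega)=\emptyset$ outside $\mathcal E$.

**Resampling.** Fix $i$ and $\omega_{-i}$. Consider the types $\omega_i'$ for which $(\omega_i',\omega_{-i})\in\mathcal E$ and $i$ is a winner. Partition them into *classes* according to the tuple $(S_k)_{k\ne i}$. By (6), there are at most $\Lambda^n$ classes.

Let $r=n^2$, and define a distribution $Q$ as follows. Draw $\omega$ conditioned on $\mathcal E$. For each winner $i$, independently draw $\omega_i^1,\dots,\omega_i^r$ from the prior conditioned on the class of $\omega_i$. For each non-winner, draw these $r$ types from the unconditioned prior.

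For a winner $i$, put
$$U_i=\bigcup_{l=1}^rS_i(\omega_i^l,\omega_{-i}).$$
For a non-winner, put $U_i=\emptyset$. The sets $U_i^*=U_i\setminus\bigcup_{k\ne i}U_k$ are pairwise disjoint. Resampling $k$ within his class leaves $S_i$ unchanged, so $U_k\cap S_i=\emptyset$ for $k\neq i$. Thus
$$S_i\cap U_i\subseteq U_i^*. \tag{7}$$

Given $\omega_{-i}$ and the class, the types $\omega_i,\omega_i^1,\dots,\omega_i^r$ are independent and identically distributed. So each item lies in $S_i\setminus U_i$ with probability at most $\max_{0\le q\le1}q(1-q)^r\le1/r$. By Markov's inequality, with probability at least $3/4$,
$$\sum_i|S_i\setminus U_i|\le4m/n. \tag{8}$$

Let $\eta=1/(8n\Lambda^n)$. Under $Q$, the probability that some winner's class has prior probability below $\eta$ is at most $2n\Lambda^n\eta=1/4$. Let $\mathcal G$ be the set of outcomes in the support of $Q$ for which (8) holds and every winner's class has prior probability at least $\eta$. Then $Q(\mathcal G)\ge1/2$.

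**Comparison with independent types.** Let $Q_0$ draw all $n(r+1)$ types independently from the prior. On $\mathcal G$ we have $Q\le2\eta^{-nr}Q_0$ pointwise. Therefore
$$Q_0(\mathcal G)\ge\eta^{nr}/4. \tag{9}$$

Fix $i$ and all the sampled types except $\omega_i$. Let $\mathcal F_i$ be the family of sets of the form
$$\bigcup_lS_i(\omega_i^l,\omega_{-i})\ \setminus\ \bigcup_{k\ne i}\bigcup_lX_{kl},\qquad X_{kl}\in\mathcal L_{ki}(\omega_k^l,\omega_{-\{i,k\}}).$$
This family has at most $\Lambda^{nr}$ members, and under $Q_0$ it is independent of $A_i$.

On $\mathcal G$, every winner $i$ has $U_i^*\in\mathcal F_i$. Indeed, when another winner $k$ is resampled, the profile stays in $\mathcal E$ and $i$ remains a winner. So (6) places the new bundle of $k$ in the stated list. For a non-winner $k$, take $X_{kl}=\emptyset$.

For a fixed set $U$, we have $\mathbb E\,e^{|U\cap A_i|}\le e^{2|U|/n}$. Hence
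$$\Pr\big[|U\cap A_i|\ge2|U|/n+t\big]\le e^{-t}.$$
Take $t=3n^4\ln\Lambda$. The $Q_0$-probability that this deviation occurs for some $i$ and some $U\in\mathcal F_i$ is at most
$$n\Lambda^{nr}e^{-t}<\eta^{nr}/4.$$
Here we used $\Lambda\ge8n$ and $1+n^3+n^3(n+1)<3n^4$.

By (9), some outcome in $\mathcal G$ has no such deviation. For this outcome, (7) and (8) give
$$\sum_i|S_i\cap A_i|\le\frac{4m}n+\sum_i\Big(\frac{2|U_i^*|}n+t\Big)\le\frac{6m}n+nt.\qquad∎$$

Comparing Lemma 7 with (3) yields $\ln\Lambda\ge m/n^6$. Since $\Lambda\le(c+1)m^{O(n)}$,
$$\ln(c+1)\ge m/n^6-O(n\ln m).$$
The assumption $m\ge n^8$ gives $m/n^6\ge n\,m^{1/8}$. So for sufficiently large $m$ we obtain $c\ge\exp(m/(2n^6))$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

The notation in this section is independent of Section 3. Add zero bidders so that $n$ is a power of two; this changes $L$ by at most one. Arrange the bidders on a line. A *dyadic interval* is the set of leaves below a node of the complete binary tree on this line.

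The mechanism runs a constant number of disjoint posted-price markets. Each market's items and prices are determined by short *seeds*, computed from bidders outside that market. A group of bidders is harmed by only a few seeds. We choose seeds so that no two groups can harm each other, which guarantees that some market succeeds. Aggarwal et al. [AFG+05] used hat-guessing ideas of this kind to derandomize digital-goods auctions.

### 4.1 Certificates

A *certificate* for a set $G$ of bidders is a pair $(p,E)$ with these properties:

- $p$ is an integer power of two, and $E\subseteq G\times M$.
- Each item occurs in at most one pair of $E$.
- $v_i(S)\ge p|S|$ whenever $\{i\}\times S\subseteq E$.

Its *mass* is $p|E|$. This is at most $\mathrm{OPT}(G)$, the optimal welfare of $G$.

In a *posted-price run*, bidders in a fixed order each buy a demand set from the remaining items. The next two lemmas use standard arguments from [DNS06, Dob07].

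**Lemma 8.** Let $(p,E)$ be a certificate. Suppose that for $e$ pairs $(i,j)\in E$, bidder $i$ takes part in a posted-price run and item $j$ is offered at price $p/2$. If all prices are nonnegative, the run has welfare at least $pe/2$.

*Proof.* Each of these $e$ items that is sold yields revenue $p/2$. Each bidder could have bought those of his items that remain unsold, so each unsold item accounts for utility at least $p/2$. Welfare is revenue plus utility. ∎

**Lemma 9.** Using $O(|G|L)$ queries to members of $G$ only, one can compute a certificate $(p(G),E(G))$ whose mass $\mu(G)$ is at least $\mathrm{OPT}(G)/(32L^2)$.

*Proof.* If $V_G=\max_{i\in G}v_i(M)$ is zero, use an empty certificate.

We first convert any allocation $(S_i^0)$ of welfare $w>0$ into a certificate of mass at least $w/(4L)$. Let $p_0$ be the power of two in $(w/(8m),w/(4m)]$, and put $p_l=2^lp_0$. Let $S_i^l$ be a demand set within $S_i^{l-1}$ at uniform price $p_l$. Since $p_L>w$, every $S_i^L$ is empty.

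For $l\ge1$ and $S\subseteq S_i^l$, subadditivity and the demand property give
$$v_i(S)\ge v_i(S_i^l)-v_i(S_i^l\setminus S)\ge p_l|S|.$$
So each level $l\ge1$ is a certificate. The demand property also gives $v_i(S_i^l)-v_i(S_i^{l+1})\le2p_l|S_i^l|$. Summing over $i$ and $l$,
$$w\le2p_0m+2\sum_{l=1}^{L-1}p_l\sum_i|S_i^l|.$$
Since $2p_0m\le w/2$, some level has mass at least $w/(4L)$.

Applied to an optimal allocation, this shows that a certificate of mass at least $\mathrm{OPT}(G)/(4L)$ exists with $p\in(V_G/(4m),V_G]$. For each power of two $p$ in this range, simulate a posted-price run of $G$ at uniform price $p/2$. By Lemma 8, the best run has welfare at least $\mathrm{OPT}(G)/(8L)$. Convert its allocation as above. ∎

The mechanism computes this certificate for every dyadic interval. This takes $O(nL^2)$ queries.

### 4.2 The table and the seeds

Define the set of *names* to be $\mathcal N=\{0,1\}^2\times\{0,\dots,33\}\times\mathbb Z_3$. Put
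$$h=2\binom{30}{26},\qquad \rho=\frac1{|\mathcal N|^{2h}L},\qquad b=\lceil32L/\rho\rceil.$$
Thus $\rho=\Theta(1/L)$ and $b=O(L^2)$.

Erdős [Erd63] showed that, for every $d$, there is a tournament on $O(d^22^d)$ vertices in which, for every set of at most $d$ vertices, some other vertex beats them all. Fix such a tournament for $d=26hb$, and call its vertices *seeds*.

A *key* consists of a bit and a set of 26 pairs (dyadic interval, seed). A *test* is a tuple $(x_1,\dots,x_h,\nu,e)$ consisting of $h$ distinct keys, a name $\nu$, and an index $e\in[L]$. Let $N$ be the number of tests. Then $\ln N=O(L^2)$. Put
$$k=\lceil32(\ln N)/\rho\rceil=O(L^3).$$

A *table* assigns to each key $x$ two functions
$$\chi_x:[n]\sqcup M\to\mathcal N,\qquad \pi_x:M\to[L].$$
A bidder–item pair $(i,j)$ *passes* a test if $\chi_{x_l}(i)=\chi_{x_l}(j)=\nu$ for all $l$, and $\pi_{x_1}(j)=e$. Two tests are *disjoint* if they share no key.

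**Lemma 10.** There is a table such that, for every matching of $k$ bidder–item pairs and every $b$ pairwise disjoint tests, the total number of passes is at least $\rho kb/2$.

*Proof.* Choose all entries independently and uniformly. For a fixed matching and fixed tests, the $kb$ pass events are independent and each has probability $\rho$. By the Chernoff and union bounds, the failure probability is at most
$$(nm)^kN^be^{-\rho kb/8}\le e^{-\rho kb/16}<1.\qquad∎$$

Fix this table. A test is *bad* for a dyadic interval $G$ if fewer than $\rho|E(G)|/2$ pairs of $E(G)$ pass it.

Scan the tests in a fixed order and greedily collect pairwise disjoint bad tests, stopping if $b$ have been collected. Let $\mathcal B(G)$ be the set of seeds that occur in their keys. It has size at most $26hb$. Define the *seed of $G$*, written $f(G)$, to be the first seed that beats all of $\mathcal B(G)$. It depends only on the valuations in $G$.

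**Lemma 11.** Suppose $E(G)\ne\emptyset$ and every bidder occurs in at most $|E(G)|/k$ of its pairs. If every key of a test contains a seed outside $\mathcal B(G)$, then the test is not bad for $G$.

*Proof.* Arrange the pairs of $E(G)$ as half-open unit arcs on a circle, with each bidder's pairs consecutive. Choose $k$ equally spaced points with a uniformly random offset. They select a matching of size $k$, and each pair is selected with probability $k/|E(G)|$.

Averaging Lemma 10 over this matching shows that any $b$ disjoint tests have at least $\rho b|E(G)|/2$ passes in total on $E(G)$. So they cannot all be bad. The greedy collection therefore has fewer than $b$ tests and is maximal. Every bad test shares a key with it, and all seeds in that key belong to $\mathcal B(G)$. ∎

Say that $G'$ is *fresh for* $G$ if $f(G')\notin\mathcal B(G)$. For any two intervals, equal or not, at least one is fresh for the other. Otherwise each of their seeds would beat the other.

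**Lemma 12.** Given two sets of 34 dyadic intervals, some interval in their union has at least nine fresh intervals in each set.

*Proof.* Suppose $u$ members of one set have at most eight fresh intervals in that set. Then $\binom u2\le8u$, so $u\le17$. Hence we can choose 17 members of each set that have at least nine fresh intervals in their own set.

If every chosen member had at most eight fresh intervals in the other set, counting pairs would give $17^2\le2\cdot17\cdot8$, which is false. ∎

### 4.3 The mechanism

Let $D$ be the least power of two that is at least $6800L^3$, and put $\theta_s=D^s$ for $s\in\mathbb Z$.

An *$s$-block* is an inclusion-minimal dyadic interval $G$ with $\mu(G)\ge\theta_s$. We use three immediate facts:

- Distinct $s$-blocks are disjoint.
- Every $(s+1)$-block contains an $s$-block.
- Whether $G$ is an $s$-block depends only on the valuations in $G$.

The *$s$-order* runs left to right if $s$ is even, and right to left if $s$ is odd. The *committee* $\mathcal K_s$ consists of the first 34 $s$-blocks in the $s$-order.

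A *market* is a triple $(a,s,I)$, where $a\in\mathbb Z$, $s\in\{a,a+1\}$, and $I$ is an interval of bidders, not necessarily dyadic, satisfying:

- **(M1)** Each end of $I$ is an end of the line or is adjacent to an $s$-block disjoint from $I$.
- **(M2)** Among the $s$-blocks disjoint from $I$, at most 33 precede $I$ and at least 34 follow $I$ in the $s$-order.
- **(M3)** At least 34 $(a+1)$-blocks are disjoint from $I$.

Its name is
$$\nu=\big(a\bmod2,\ \ s-a,\ \ \#\text{preceding blocks},\ \ \#\text{following blocks}\bmod3\big),$$
where the blocks are those counted in (M2).

For $s'\in\{a,a+1\}$, a *panel* of the market at scale $s'$ is any set of 26 among the first 30 $s'$-blocks disjoint from $I$, in the $s'$-order. The panel's key consists of the bit $s'\bmod2$ and the pairs $(G,f(G))$ for its members. Each market thus has $h$ distinct keys $x_1,\dots,x_h$, listed in a fixed order.

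The market *owns* an item or a bidder $o$ if $\chi_{x_l}(o)=\nu$ for all $l$. It prices an owned item $j$ at $\theta_s2^{-\pi_{x_1}(j)}$.

The market *admits* a bidder $t\in I$ if:

- **(A1)** At most one $s$-block inside $I$ does not contain $t$.
- **(A2)** Every $(a+3)$-block contains $t$.

A market is *open* if it admits some bidder.

**Allocation and payments.** For each open market, simulate a posted-price run on its owned items. The participants are its owned bidders in $I$, from left to right. A participant who is admitted receives his simulated purchase and pays its price. A bidder who is not an admitted participant of any market receives nothing and pays nothing.

### 4.4 Feasibility and truthfulness

**Lemma 13.** On every profile:

1. Each panel of an open market at scale $s'$ is contained in $\mathcal K_{s'}$.
2. Two distinct open markets have a common key and different names.

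*Proof.* Let $(a,s,I)$ be open. By (M1), every $s$-block lies inside $I$ or is disjoint from it. By (A1), at most two lie inside.

We claim that $I$ meets at most four members of $\mathcal K_{s'}$, for $s'\in\{a,a+1\}$. If $s'\ge s$, at most two $s'$-blocks lie inside $I$, and at most two others cross its ends. If $s'=s-1$, the 34 following blocks in (M2) contain 34 $s'$-blocks that precede $I$ in the $s'$-order. In that case $I$ meets no member of $\mathcal K_{s'}$. This proves the claim, and part 1 follows.

Now take open markets with first coordinates $a\le a'$. Suppose $a'\ge a+2$. Then (M3) for the second market gives two disjoint $(a+3)$-blocks. This contradicts (A2) for the first market. So $a'\le a+1$, and the markets share a scale $s'$.

At least 26 members of $\mathcal K_{s'}$ avoid both markets' intervals. Take the first 26 of these. They lie among the first 30 blocks that avoid either one of the intervals, because the other interval meets at most four committee members. So they form a panel of both markets, which gives a common key.

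Finally, suppose the names agree. Then $a=a'$ by parity, and the values of $s$ agree. The numbers of preceding blocks agree. Each interval contains zero, one or two blocks, and the numbers of following blocks agree modulo 3, so these numbers are equal too. By (M1), the two counts determine both ends of the interval. Hence the markets coincide. ∎

By part 2, no item or bidder is owned by two open markets. So the allocation is feasible, and each bidder participates in at most one run. The runs need at most $n$ further queries. The open markets can be listed from the certificates, since (M3) and (A2) allow at most two values of $a$ for each admitted bidder.

To see truthfulness, fix a bidder $t$ and a triple $(a,s,I)$ with $t\in I$. Whether this triple is a market depends only on valuations outside $I$. The same holds for its name, keys, ownership and prices. Whether it admits $t$ depends only on blocks that do not contain $t$. The items remaining at $t$'s turn depend only on these data and on earlier participants.

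Thus $v_{-t}$ alone determines whether $t$ receives an offer, and which items and prices it contains. There is at most one offer, and $t$ receives a demand set from it. The mechanism is therefore truthful and individually rational.

### 4.5 Welfare

Let $V=\max_iv_i(M)$. Assume that $\mathrm{OPT}>0$ and $V\le\mathrm{OPT}/(kD^3)$, noting that $kD^3=O(L^{12})$. Choose $a$ with
$$\theta_{a+2}\le\mathrm{OPT}<\theta_{a+3}.$$
Then $V\le\theta_a/k$, and there are no $(a+3)$-blocks.

**There are many blocks.** Let $q$ be the number of $(a+1)$-blocks. No single bidder is such a block. Hence the maximal dyadic intervals containing no $(a+1)$-block partition the line. There are at most $2qL+1$ of them, since each is the root or a child of an interval containing a block. By Lemma 9, each has optimal welfare at most $32L^2\theta_{a+1}$. Therefore
$$D\theta_{a+1}\le\mathrm{OPT}\le(2qL+1)\,32L^2\theta_{a+1},$$
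which gives $q\ge68$. There are then at least 68 $a$-blocks as well.

**One market succeeds.** Apply Lemma 12 to $\mathcal K_a$ and $\mathcal K_{a+1}$. It gives $s\in\{a,a+1\}$ and a block $G\in\mathcal K_s$ with at least nine fresh intervals in each committee. Let $I$ be the maximal interval that contains $G$ and meets no other $s$-block.

The triple $(a,s,I)$ is a market. Condition (M1) holds by construction. Condition (M2) holds because $G$ is among the first 34 of at least 68 blocks. Condition (M3) holds because $I$ meets at most three $(a+1)$-blocks. This market admits every bidder in $I$.

Write $(p,E)=(p(G),E(G))$. Since $p|E|\ge\theta_s$,
$$\theta_s/m\le p\le V\le\theta_s.$$
So $p/2=\theta_s2^{-e}$ for some $e\in[L]$. Also, each bidder occurs in at most $V/p\le|E|/k$ pairs of $E$.

Consider the test formed by this market's keys, its name, and $e$. By Lemma 13, each panel omits only eight members of its committee, so it contains an interval that is fresh for $G$. By Lemma 11, at least $\rho|E|/2$ pairs of $E$ pass the test.

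For each passing pair, the bidder participates in this market and the item is offered at price $p/2$. All participants are admitted, so they all receive their purchases. By Lemma 8, the welfare is at least
$$\frac{\rho\,p|E|}4\ \ge\ \frac{\rho\,\theta_a}4\ \ge\ \frac{\rho\,\mathrm{OPT}}{4D^3}\ =\ \Omega\Big(\frac{\mathrm{OPT}}{L^{10}}\Big).$$
This proves Theorem 2. ∎

## 5. Proof of Corollary 3

Flip a fair coin. On heads, sell $M$ by a second-price auction among all bidders. On tails, run the mechanism of Theorem 2 on the subadditive bidders. Both branches are deterministic and truthful.

The optimum is the larger of $z$ and the optimum of the subadditive bidders. If some bidder values $M$ at more than $\mathrm{OPT}/(CL^{12})$, the first branch obtains at least that much welfare. Otherwise the subadditive bidders attain the optimum and the hypothesis of Theorem 2 holds. The second branch then obtains at least $\mathrm{OPT}/(CL^{10})$. ∎
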